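\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\jC{{\mathscr C}}
\def\jD{{\mathscr D}}
\def\jN{{\mathscr N}}
\def\jP{{\mathscr P}}
\def\jU{{\mathscr U}}
\def\ka{\kappa}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\Id{{\rm Id}}
\def\norm#1{\Vert#1\Vert}

\title{\textbf{Ergodic components of almost full measure near Hamiltonian systems with noncommutative symmetry}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a $C^\infty$ Hamiltonian invariant under a compact connected Lie group, and let $\Sigma$ be a compact regular energy level. Assume that, on a connected open subset of $\Sigma$ of full measure, the momentum lies on coadjoint orbits of a fixed type and of dimension at least $6$. Nothing else is assumed about the dynamics. We prove that for each $\delta>0$ there are Hamiltonians arbitrarily $C^\infty$--close to $H$ for which a single ergodic component carries a proportion larger than $1-\delta$ of the Liouville measure of the level.

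This applies to any system to which four harmonic oscillators are added, and to a gas of $N\geq2$ particles with any smooth Euclidean invariant interaction in an isotropic harmonic trap. By KAM theory, the conclusion is false for commutative symmetry. The perturbation makes the first integrals of $H$ run a pseudorandom generator, whose output drives the remaining variables.
\end{abstract}

\section{Introduction and main result}

This paper shows that Boltzmann's ergodic hypothesis holds, outside a set of arbitrarily small measure, for suitable $C^\infty$--small perturbations of \emph{every} Hamiltonian system with enough noncommutative symmetry. The unperturbed system may be integrable, chaotic, or an unknown mixture of both.

\medskip

Most results on the instability of small perturbations concern exceptional orbits. Marco and Sabbagh \cite{MSab} start from the product of a rotator with a generic classical system on $\T^2$, and obtain one orbit whose actions are asymptotically dense in the energy sphere. Kaloshin, Zhang and Zheng \cite{KZZ} obtain an orbit whose closure has almost full measure, in connection with Herman's question on the quasi-ergodic hypothesis \cite{H98}. For generic Arnold diffusion we refer to \cite{KZ,G26}. Near products in which one factor has a horseshoe, there are transitive or ergodic invariant laminations \cite{MS04,NP,P26}, but these have zero volume.

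Sets of positive volume have been reached in two ways. Katok \cite{K73} constructed ergodic perturbations of flows which are contained in a torus action, by approximation by conjugation \cite{AK}. This requires a conjugacy to a rigid model at each step. The other way is to create hyperbolicity \cite{HPT,BT}. To act on the whole phase space, this hyperbolicity has to dominate the given dynamics, and a small perturbation cannot achieve this if the given system is already chaotic. Our construction needs neither a model for the dynamics nor domination.

\medskip

All functions and manifolds are $C^\infty$, and $\T=\R/\Z$. We write $\Phi_t^H$ for the flow of a Hamiltonian $H$ and set $\Phi^H=\Phi^H_1$. Let $\Gamma$ be a compact connected Lie group acting on a symplectic manifold $M$, with equivariant moment map $\mu:M\to\mathfrak g^*$. Let $H$ be a $\Gamma$--invariant function, and let $\Sigma=H^{-1}(E)$ be a compact regular level, endowed with its Liouville measure. Recall that the points of an open face $\sigma$ of a Weyl chamber (possibly the open chamber itself) have a common stabilizer $\Gamma_\sigma$, which is connected, and that the coadjoint orbit $O=\Gamma/\Gamma_\sigma$ is simply connected.

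\begin{definition}
The level $\Sigma$ has {\em symmetry rank $2d$} if there is an open face $\sigma$ with $\dim O=2d$ such that $M_\sigma=\mu^{-1}(\Gamma\cdot\sigma)$ is open in $M$, and $M_\sigma\cap\Sigma$ is connected and has full measure in $\Sigma$.
\end{definition}

Thus $2d$ is the typical rank of the matrix of Poisson brackets of the components of $\mu$. By an \emph{ergodic component} we mean an invariant set of positive Liouville measure on which the flow is ergodic. The $C^\ka$ norms are taken on a fixed compact neighborhood of $\Sigma$, which will contain the supports of our perturbations.

\begin{thm}\label{thm:main}
Assume that $\Sigma$ has symmetry rank at least $6$. Then for every integer $\ka$ and every $\delta>0$ there is a $C^\infty$ Hamiltonian $H'$, with $\norm{H'-H}_{C^\ka}<\delta$, whose flow on $H'^{-1}(E)$ has an ergodic component of normalized Liouville measure larger than $1-\delta$.
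\end{thm}

In particular, outside a set of initial conditions of measure $\delta$, the time average of a bounded observable $\psi$ differs from its microcanonical average by at most $2\delta\norm{\psi}_\infty$. As $\delta\to0$, these orbits become asymptotically dense in the whole energy level, and not only in projection. The rank which is needed depends neither on $\ka$ nor on the number of degrees of freedom.

\begin{cor}\label{cor:examples}
The conclusion of Theorem~\ref{thm:main} holds on every compact connected regular level of the following systems.
\begin{enumerate}
\item $H(x,z)=K(x)+\frac12|z|^2$, $z\in\C^4$, where $K$ is any Hamiltonian on any symplectic manifold, for instance any classical system $\frac12\norm{r}^2+U(\theta)$ on $\A^n=\T^n\times\R^n$.
\item $H=\sum_{i=1}^N\big(\frac{1}{2m_i}|p_i|^2+\frac{m_i}{2}|q_i|^2\big)+U(q_1,\dots,q_N)$, with $N\geq2$ and $q_i\in\R^3$, where $U$ is any smooth potential invariant under translations and rotations.
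\item The geodesic flow of any left invariant metric on a compact connected Lie group $\Gamma$ with $\dim\Gamma-{\rm rank}\,\Gamma\geq6$, for instance the free rigid body in dimension at least $5$.
\end{enumerate}
\end{cor}

Noncommutativity cannot be dispensed with. The system $\frac12\norm r^2$ on $\A^n$, $n\geq 2$, is invariant under $\T^n$, and after a small perturbation KAM tori fill most of a given positive energy level, so that all ergodic components are small. We do not treat the ranks $2$ and $4$. We also do not obtain $\delta=0$, and our perturbations are not potentials. They are specially designed, and no genericity is claimed.

Theorem~\ref{thm:main} will be deduced from the following result on maps. A \emph{box} is a product of intervals in Darboux coordinates, and $|\cdot|$ denotes the volume.

\begin{thm}\label{thm:product}
Let $Y\subset\R^4$ be a bounded open box, let $Z$ be a connected relatively compact open subset of a symplectic manifold $W$, and let $f$ be any symplectic diffeomorphism of $Z$. For every $\ka$ and $\delta>0$ there exist a $C^\infty$ function $P$ on $\R\times\R^4\times W$, which vanishes outside $]0,1[\times Y\times Z$ and satisfies $\norm P_{C^\ka}<\delta$, and a Cantor set $\jC\subset Y$ with $|\jC|>(1-\delta)|Y|$, such that $(\Id\times f)\circ\Phi^P$ preserves $\jC\times Z$ and is ergodic on it.
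\end{thm}

Here is the idea. Independent random kicks of size $a$ mix $Z$ in about $a^{-2}$ steps, whatever $f$ is. We read the kicks off the variable $y\in Y$, through a coupling $a\sum_jh_j(y)k_j(z)$. Where the $h_j$ are locally constant, $z$ does not react on $y$. This is the principle of Herman's coupling lemma, used in \cite{MS02,MS04}. The difficulty is to keep \emph{most} points $y$ in that region forever, while feeding $Z$ with a long enough random sequence. If the sequence is stored term by term in small cells, smallness in $C^\ka$ forces $a$ to be so small that the sequence is too short. We compute it instead. A generator with a circuit of polynomial size in $t$ produces $5^t$ terms, and we realize it with polynomial bounds on the derivatives. The kicks then have size $a=t^{-C(\ka)}$, and $5^t\gg a^{-2}$ for every $\ka$.

\medskip

The sections are arranged in the following way.

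\smallskip
$\bullet$ Section 2 uses the symmetry to split off, on most of $\Sigma$, six variables on which $H$ does not depend. Two of them will provide a Poincar\'e section, and the other four form the box $Y$.

\smallskip
$\bullet$ Section 3 is combinatorial. We put the generator of Impagliazzo, Nisan and Wigderson \cite{INW} in the form of a single cyclic permutation, with the help of Barrington's commutator trick \cite{Ba}.

\smallskip
$\bullet$ Section 4 realizes this permutation by a small Hamiltonian on $Y$, and couples it with $Z$.

\smallskip
$\bullet$ Section 5 iterates the construction and completes the proofs.

\section{Splitting of symmetric systems}

In this section $\Sigma$ has symmetry rank $2d\geq6$. After shrinking $M$, we assume that $H$ is a proper submersion onto an interval $]E-e,E+e[$. We first fill the coadjoint orbits with long thin polydiscs of a common cross section, and then lift their coordinates to $M$.

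\subsection{Filling the coadjoint orbits}

We write the points $(q,p)\in\R^{2d}$ as $(\xi,\zeta)$, with $\zeta=(q_1,p_1)$ and $\xi=(u,v)=(q_j,p_j)_{j\geq2}$. Let $D(A)$ be the open disc of area $A$ centered at $0$ in the $\zeta$--plane, and set $R(\alpha,\beta)=\{|u_j|<\alpha,\ |v_j|<\beta\}$. The next lemma is an elementary form of symplectic folding.

\begin{lemma}\label{lem:fold}
Let $B=\{|q_i|<a_i,\ |p_i|<1\}$ and $\eta>0$. For all small $\beta$, and all $\alpha$ small with respect to $\beta$, there is a symplectic embedding of some $R(\alpha,\beta)\times D(A)$ into $B$ whose image has volume larger than $(1-\eta)|B|$, and which is the inclusion on $R(\alpha,\beta)\times D(a)$ for some $a>0$.
\end{lemma}

\begin{proof}
Fix $\vartheta<1$ close to $1$ and let $h$ be small. In the $q$--box, consider the segments parallel to the first axis through the points of $(2h\Z)^{d-1}$, keeping the part at distance at least $3h$ from the boundary. Order them so that consecutive ones are adjacent, and join them alternately at both ends by smooth planar convex U--turns of curvature less than $1/(\vartheta h)$. We get a curve $c(s)$, parametrized by arc length with $c(0)=0$ and $c'(0)=e_1$. Let $(\nu_j)_{j\geq2}$ be its parallel normal frame with $\nu_j(0)=e_j$, so that $\nu_j'=-\varkappa_jc'$. The tube $|u_j|<\vartheta h$ is embedded, and its cotangent lift
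$$
q=c(s)+\sum_ju_j\nu_j(s),\qquad p=\frac{b\,c'(s)}{1-\sum_ju_j\varkappa_j(s)}+\sum_jv_j\nu_j(s)
$$
satisfies $p\,dq=b\,ds+v\,du$. We restrict it to $|v_j|<\vartheta$ and $|b|<b_0(s)$, where $b_0\leq\vartheta$ is positive and continuous, equals $\vartheta$ on most of each segment, and is very small on the turns. The image lies in $B$, and its relative volume is close to $\vartheta^{2d-1}$ for small $h$. The map is the inclusion for $(s,b)$ near $0$. The simply connected domain $\{|b|<b_0(s)\}$ is symplectomorphic to a disc $D(A)$ by a map which is the identity near $0$. This gives an embedding with the required properties and with cross section $R(\vartheta h,\vartheta)$.

Now let $\beta<\vartheta$ and $L(u,v,\zeta)=(\vartheta u/\beta,\beta v/\vartheta,\zeta)$. The diagonal isotopy from $\Id$ to $L$ sends the compact set $\{u=0,\ \zeta=0,\ |v_j|\leq\vartheta\}$ into itself. Cutting it off, we get a symplectic diffeomorphism $\widetilde L$ of $B$, independent of $h$, which equals $L$ near this set. For $h$ small, we compose the previous embedding with $\widetilde L$ on the left and $L^{-1}$ on the right. This proves the lemma with $\alpha=\vartheta^2h/\beta$.
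\end{proof}

We identify $\Gamma\cdot\sigma$ with $O\times\sigma$. This is a Poisson manifold with symplectic leaves $(O,\omega_\la)$, $\la\in\sigma$. We will use the following theorem of Schlenk \cite[Theorem 3]{Sch}: \emph{a connected symplectic manifold of finite volume contains symplectically embedded polydiscs of relative volume arbitrarily close to $1$.} Note that an open polydisc is symplectomorphic to a box $B$ as above.

\begin{lemma}\label{lem:fill}
Let $\Lambda$ be a convex open subset of $\sigma$ with compact closure in $\sigma$, let $\nu$ be a finite measure on $\Lambda$, and let $\eta>0$. There exist $R=R(\alpha,\beta)$, a lower semicontinuous function $A>0$ on $\Lambda$ with finitely many values, and symplectic embeddings
$$
\psi_\la:R\times D(A(\la))\to(O,\omega_\la),
$$
jointly smooth in $(\xi,\zeta,\la)$, whose images have relative volume larger than $1-\eta$ for $\nu$--almost every $\la$.
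\end{lemma}

\begin{proof}
Since $\overline\Lambda$ is compact and convex, there is a smooth family of Darboux charts $g_\la$ of $(O,\omega_\la)$, defined on a fixed ball centered at $0$, for $\la$ near $\overline\Lambda$. Given $\la_0\in\overline\Lambda$, Schlenk's theorem gives an embedding of a neighborhood of a closed box $\overline B$ into $(O,\omega_{\la_0})$, such that $B$ has relative volume larger than $1-\eta/2$. Any two germs of Darboux charts differ by a Hamiltonian diffeomorphism, so we may assume that it equals $g_{\la_0}$ near $0$.

Extend it, for $\la$ near $\la_0$, to a smooth family of embeddings equal to $g_\la$ near $0$. The pull-back of $\omega_\la$ is close to the standard form, and equal to it near $0$. Moser's argument, with the radial primitive, then yields a smooth family of symplectic embeddings of $B$ which still equal $g_\la$ near $0$, and have relative volume larger than $1-\eta/2$.

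Cover $\overline\Lambda$ by finitely many such neighborhoods, with $\nu$--null boundaries. We get disjoint open sets $\Lambda_j\subset\Lambda$, whose union has full measure, and one such family over each of them. Compose these families with the embeddings of Lemma~\ref{lem:fold}, with the same small $\alpha,\beta$ for all $j$. This defines $A(\la)=A_j$ and $\psi_\la$ over $\Lambda_j$. For some $a>0$, all these maps equal $g_\la$ on $R\times D(a)$. For the other values of $\la$ we set $A(\la)=a$ and $\psi_\la=g_\la$.
\end{proof}

\subsection{Coordinates on the phase space}

\begin{prop}\label{prop:split}
Let $\eta>0$. There exist a bounded open box $Y\subset\R^4$, a symplectic manifold $W$, a function $G:W\to\,]E-e,E+e[$, a smooth map $\varpi$ from $W$ to an open subset $\jN$ of a Euclidean space, and a bounded lower semicontinuous function $A>0$ on $\jN$, with the following properties.
\begin{itemize}
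\item The map $(\varpi,G)$ is proper and constant on the orbits of $G$.
\item An open set $V\subset M$ is symplectomorphic to
$$
\big\{(y,\tau,I,w)\in Y\times\T\times\R\times W\mid 0<I<A(\varpi(w))\big\},
$$
with the product structure, and $H=G(w)$ in these coordinates.
\item There is a compact connected set $K\subset\{(I,w)\mid G(w)=E,\ 0<I<A(\varpi(w))\}$ such that $Y\times\T\times K$ has relative measure larger than $1-\eta$ in $\Sigma$.
\end{itemize}
\end{prop}

\begin{proof}
The equivariant map $M_\sigma\cap\Sigma\to O$ is a fibration with fiber $\Sigma_\sigma=\Sigma\cap\mu^{-1}(\sigma)$. As $O$ is simply connected, the manifold $\Sigma_\sigma$ is connected. Choose a compact connected $\Gamma_\sigma$--invariant set $K_0\subset\Sigma_\sigma$ such that $\Gamma K_0$ has relative measure larger than $1-\eta/2$. Apply Lemma~\ref{lem:fill} with $\eta/2$, to some $\Lambda\supset\mu(K_0)$ and to the image $\nu$ of the Liouville measure. We get coordinates $(\xi,\zeta,\la)$ on an open set $\jU\subset O\times\sigma$. Since $d\geq3$, we can write $\xi=(y,\xi')\in Y\times R'$, where $y$ consists of two conjugate pairs ($R'$ is a point if $d=3$).

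We pull these functions back by the Poisson map $\mu$. The six components of $(y,\zeta)$ have canonical brackets, and they commute with $H$, $\xi'$ and $\la$. Their Hamiltonian vector fields commute with each other and are tangent to the compact orbits of $\Gamma$. Their flows are therefore defined as long as the projected flows remain in $\jU$, where they are the translations of $(y,\zeta)$ in the convex set $Y\times D(A(\la))$.

Set $W=\{y=0,\ \zeta=0\}\subset\mu^{-1}(\jU)$, $G=H|_W$, $\varpi=(\xi',\la)$ and $\jN=R'\times\Lambda$. The tangent spaces of $W$ are the symplectic orthogonals of the six vector fields. So $W$ is symplectic, and its flow-out identifies $\mu^{-1}(\jU)$ symplectically with $\{(y,\zeta,w)\mid y\in Y,\ \zeta\in D(A(\la(w)))\}$. We remove $\{\zeta=0\}$ and take symplectic polar coordinates $(\tau,I)$ in $\zeta$. This proves the second item, and the first follows from the properness of $H$.

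Since $\jN$ is convex, the map $(\xi',\la)\mapsto\psi_\la(0,\xi',0)\in\Gamma/\Gamma_\sigma$ has a continuous lift $\gamma(\xi',\la)\in\Gamma$. Hence
$$
W\cap\Gamma K_0=\{\gamma(\xi',\mu(x))\,x\mid\xi'\in R',\ x\in K_0\}
$$
is connected. As $A$ is bounded below, $K_1=\{(I,w)\mid w\in W\cap\Gamma K_0,\ 0<I<A(\la(w))\}$ is connected too. The Liouville measure is $\Gamma$--invariant, so the set $Y\times\T\times K_1=V\cap\Gamma K_0$ has relative measure larger than $(1-\eta/2)^2$. We take for $K$ a large compact connected subset of the component of the manifold $\{G=E,\ 0<I<A\}$ which contains $K_1$.
\end{proof}

\section{Pseudorandom cycles}

We now construct the permutation which will govern the kicks. Let $\Z_5=\Z/5\Z$. The symbol $\E$ denotes the uniform average over a finite set.

\begin{definition}
A {\em gate} is a permutation of $\Z_5^n$ which acts by a permutation of $\Z_5^2$ on two consecutive digits and fixes the others. The {\em length} of a permutation is the least number of gates of which it is the product. An {\em instruction} is a permutation which adds a constant to one digit, provided that certain other digits take prescribed values.
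\end{definition}

\begin{lemma}[after Barrington \cite{Ba}]\label{lem:instr}
For $n\geq2$, an instruction has length at most $8n^3$.
\end{lemma}

\begin{proof}
Given a condition $c$ on the other digits and a $5$--cycle $\alpha$, let $\alpha_c$ be the map which applies $\alpha$ to the target digit when $c$ holds. The commutator of $\alpha_c$ and $\beta_{c'}$ is $[\alpha,\beta]_{c\,{\rm and}\,c'}$. The commutator of $(01234)$ and $(02431)$ is a $5$--cycle, so by conjugation every $5$--cycle is a commutator of two $5$--cycles. By induction, an instruction with at most $2^j$ prescribed digits is a product of at most $4^j$ permutations which involve two digits each. We may take $4^j\leq4n^2$. Each factor has length at most $2n$, by exchanges of consecutive digits.
\end{proof}

Fix $r\geq1$, and let $\rho(w)\in\Z_5^r$ denote the first $r$ digits of a word $w$.

\begin{prop}\label{prop:prg}
There is $C>0$ such that for every large integer $t$ there exist $n\in[t+r,t^3]$ and a permutation $\pi$ of $\Z_5^n=\Z_5^{n-t}\times\Z_5^t$ with the following properties, where $T=5^t$.
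\begin{enumerate}
\item $\pi$ is a single cycle, and its length as a product of gates is at most $t^C$.
\item The orbit of $0$ under $\pi^T$ is $\Z_5^{n-t}\times\{0\}$.
\item Set $j(s,i)=\rho(\pi^i(s,0))$. For all operators $A_i(j)$ of norm at most $1$ on a Hilbert space, $0\leq i<T$, $j\in\Z_5^r$,
$$
\Big\Vert\,\E_s\big[A_0(j(s,0))\cdots A_{T-1}(j(s,T-1))\big]-\big(\E_jA_0(j)\big)\cdots\big(\E_jA_{T-1}(j)\big)\Big\Vert\leq2^{-t}.
$$
\end{enumerate}
\end{prop}

The recursion in the proof is that of \cite{INW}. Its analysis in operator norm, which does not depend on the dimension, is in the spirit of \cite{RV,HPV}.

\begin{proof}
Choose $p$ with $t^3\leq5^p<5t^3$. Set $L=4t$ and $n=t+r+4Lpt=O(t^2\log t)$.

\smallskip
$\bullet$ There is a map $\Theta:\Z_5^p\to\Z_5^n$ such that $|\E_x\chi(\Theta(x))|\leq\frac12$ for all nontrivial characters $\chi$ of $\Z_5^n$. Indeed, by Hoeffding's inequality, a random map fails with probability at most $4\cdot5^n\exp(-5^p/16)<1$. The same bound holds for the truncations of $\Theta$ to its first digits.

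\smallskip
$\bullet$ Write a word as $(s,i)$, where
$$
s=(s_0,e_1,\dots,e_t),\qquad s_0\in\Z_5^r,\qquad e_m=(e_{m,1},\dots,e_{m,4L})\in(\Z_5^p)^{4L},
$$
and $i=(i_1,\dots,i_t)$ is identified with the integer $\sum_m i_m5^{m-1}$. Set $s_{<m}=(s_0,e_1,\dots,e_{m-1})$. For $0\leq c\leq4$, let $D_m^c$ be the permutation which adds the truncation of $\sum_{l=1}^{cL}\Theta(e_{m,l})$ to $s_{<m}$. Define
$$
D(s,i)=\big(D_1^{i_1}\circ\cdots\circ D_t^{i_t}(s),\,i\big),\qquad\pi=D\circ\pi_0\circ D^{-1},
$$
where $\pi_0$ is the addition of $1$ modulo $5^n$, the digits $i_1,\dots,i_t$ being the least significant ones. Then $\pi$ is a single cycle. The map $\pi_0$ is a product of $n$ instructions. The map $D$ is a product of instructions indexed by $m$, $c$, $l$, the value of $e_{m,l}$ and the target digit, and their number is polynomial in $t$. So Lemma~\ref{lem:instr} gives the first item. Since $D(s,0)=(s,0)$, the second item holds, and $\pi^i(s,0)=D(s,i)$ for $0\leq i<T$.

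\smallskip
$\bullet$ The sequence $S_m=(j(s,i))_{0\leq i<5^m}$ depends only on $(s_{<m},e_m)$. It is the concatenation of $S_{m-1}(x_0),\dots,S_{m-1}(x_4)$, where $x_c=s_{<m}+\sum_{l\leq cL}\Theta(e_{m,l})$. Let $\eps_m$ be the supremum of the errors in the third item for the sequence $S_m$, so that $\eps_0=0$.

When $s$ is uniform, $x_0,\dots,x_4$ is a stationary random walk on a finite abelian group. Let $\mathcal W$ be its transition operator, acting on square integrable functions with values in the Hilbert space, and let $\iota$ be the inclusion of the constants. The Fourier transform gives $\norm{\mathcal W-\iota\iota^*}\leq2^{-L}$. Let $B_c(x)$ be the product of the operators along the $c$--th fifth of the sequence when $x_c=x$, and regard $B_c$ as a multiplication operator. The averaged product is
$$
\iota^*B_0\mathcal WB_1\mathcal WB_2\mathcal WB_3\mathcal WB_4\,\iota .
$$
It is within $4\cdot2^{-L}$ of $(\E B_0)\cdots(\E B_4)$. Therefore $\eps_m\leq5\eps_{m-1}+4\cdot2^{-L}$, and $\eps_t\leq5^t2^{-4t}\leq2^{-t}$.
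\end{proof}

\section{Construction of the perturbation}

A time dependent Hamiltonian on a manifold $X$ is called \emph{admissible} if it has compact support in $]0,1[\times X$. Its norms include the time derivatives. A product of $m$ time-one maps of such Hamiltonians is generated by their concatenation, at the cost of a factor $m^{\ka+1}$ in the $C^\ka$ norm.

\subsection{Permutations of rectangles}

We encode digits by a baker map, as in Moore's simulation of Turing machines \cite{Mo}. Since only $n$ digits are ever read, the set of valid codes is invariant and has almost full area.

For $0<\gamma\leq\frac12$ and $c\in\{0,\dots,4\}$, set $a_c(x)=\frac15(c+(1-\gamma)x)$. For a word $w$ with $n$ digits, set
$$
I_w=a_{w_1}\circ\cdots\circ a_{w_n}([0,1]),\qquad R_w=I_w\times[0,1].
$$
These rectangles are disjoint and have total area $(1-\gamma)^n$.

\begin{lemma}\label{lem:baker}
There are a closed disc $\Delta\supset[0,1]^2$ and constants $C_\ka$, independent of $n$ and $\gamma$, with the following property. If a permutation $\pi$ of $\Z_5^n$ is a product of $m$ gates, then some product of at most $6nm$ time-one maps of admissible Hamiltonians on the interior of $\Delta$, of $C^\ka$ norm at most $C_\ka\gamma^{-\ka}$, sends each $R_w$ to $R_{\pi(w)}$ by a translation.
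\end{lemma}

\begin{proof}
Let $\mathcal B(x,x')=(a_c^{-1}(x),a_c(x'))$ on $I_c\times[0,1]$. Given a permutation of $\Z_5^2$, let $\mathcal S$ be the corresponding permutation of the $25$ rectangles $I_{cc'}\times[0,1]$ by translations. Then $\mathcal B^{1-j}\mathcal S\mathcal B^{j-1}$ realizes the gate on the digits $j,j+1$, by translations. It is thus enough to extend $\mathcal B$ and $\mathcal S$ as products of three time-one maps.

Each of them consists of at most $25$ area preserving affine maps between two families of parallel rectangles, which are separated by gaps of width at least $\gamma/50$. Take a function which equals $2k$ on the $k$--th interval of the first family and has $C^\ka$ norm $O(\gamma^{-\ka})$. The associated shear, cut off far away, translates the rectangles to positions at mutual distance at least $1$. A second shear does the same for the target family.

It remains to carry the first separated family onto the second. We pull the rectangles out one at a time, park them far from each other, apply the required diagonal linear maps, and slide them into their places. These affine isotopies have bounded speeds, and keep the rectangles at a distance bounded below, uniformly in $\gamma$. Their quadratic Hamiltonians can therefore be cut off with uniformly bounded norms.
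\end{proof}

The disc $\Delta$ is much larger than the square, so we let many squares share the same free space.

\begin{lemma}\label{lem:room}
Given $\eta>0$, there are a power $N_0$ of $4$ and disjoint closed squares $S_1,\dots,S_{N_0}$ in $]0,1[^2$, translates of each other and of total area larger than $1-\eta$, such that:
\begin{itemize}
\item the homothety $[0,1]^2\to S_i$ extends to an embedding of $\Delta$ into $]0,1[^2$, with constant Jacobian, which misses the other squares;
\item the time-one map of some admissible Hamiltonian on $]0,1[^2$ permutes the squares cyclically by translations.
\end{itemize}
\end{lemma}

\begin{proof}
Take a regular array of total area $1-\eta/2$, so fine that $|\Delta|\,|S_i|<\eta/2$. We use two standard consequences of Moser's theorem. A closed disc embeds symplectically into any connected surface of larger area. Any two symplectic embeddings of a finite disjoint union of closed discs or squares into a connected surface differ by a compactly supported Hamiltonian diffeomorphism. We apply them to $]0,1[^2\setminus\bigcup_{j\neq i}S_j$ for the first item, and to $]0,1[^2$ for the second.
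\end{proof}

\subsection{Periodic cells for a map close to the identity}

A \emph{cell} is the image in $\R^4$ of a product of two closed planar rectangles, under a symplectic embedding defined on a neighborhood of it. In the next statement, $n$ and $\pi$ are given by Proposition~\ref{prop:prg}.

\begin{prop}\label{prop:machine}
Fix a cell $Y$, integers $r,\ka$ and $\eta>0$. There is $C>0$ such that for all large $t$ there exist an integer $q$, a multiple $Q$ of $5^n$, a cell $Y_0\subset Y$, and functions $g$ and $(h_j)_{j\in\Z_5^r}$ with compact support in the interior of $Y$, which have the following properties. Set $\varphi=\Phi^g$ and $Y_m=\varphi^m(Y_0)$.
\begin{enumerate}
\item $\norm g_{C^\ka}\leq1/t$ and $\norm{h_j}_{C^\ka}\leq t^C$.
\item The sets $Y_m$, $0\leq m<qQ$, are disjoint, have diameter less than $\eta$, and have total volume larger than $(1-\eta)|Y|$. Moreover $\varphi^{qQ}=\Id$ on $Y_0$.
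\item Near $Y_m$, one has $h_j\equiv1$ if $m=qm'$ with $\rho(\pi^{m'}(0))=j$, and $h_j\equiv0$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $Y$ is a product of two rectangles, and it is enough to get the second item with a fixed multiple of $\eta$. A quantity is called \emph{polynomial} if it is at most $t^C$ for large $t$, with $C$ independent of $t$.

\smallskip
$\bullet$ In the interior of each rectangle, take a tubular neighborhood of width less than $\eta$ of a smooth closed serpentine curve, with relative area larger than $1-\eta$. In tubular coordinates the area form is $(1-\varkappa(s)u)\,ds\,du$, and its integral in $u$ does not depend on $s$. The two annuli therefore have symplectic coordinates
$$
(\tau,I)\in\T\times[0,c_1],\qquad(\theta,J)\in\T\times[0,c_2],
$$
in which the level sets of $\tau$ and $\theta$ are the normal segments, of length less than $\eta$.

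\smallskip
$\bullet$ Take $\gamma=\eta/n$. We transport Lemma~\ref{lem:baker} by the embeddings of Lemma~\ref{lem:room}, so as to realize $\pi$ in each of the squares $S_i$ in turn, and we then permute the squares cyclically. The result is generated by a Hamiltonian $b_0(\tau,\cdot)$ on $]0,1[^2$, supported in the time interval $]\frac14,\frac12[$ and in a compact set independent of $t$. Its $C^\ka$ norm is polynomial. Extend it periodically in the first space variable, and set
$$
b(\tau,\theta,J)=\frac{c_2}{N}\,b_0\Big(\tau,N\theta,\frac J{c_2}\Big)+\frac{\beta(\tau)}NJ,
$$
where $\beta$ is a fixed function of integral $1$ supported in $]\frac12,\frac34[$. We choose for $N\geq t$ a polynomial power of $3$ such that $\norm b_{C^0}\leq1/t$. The norm $\norm b_{C^\ka}$ is still polynomial.

The second annulus now contains $Q=NN_05^n$ rectangles, indexed by a sector $\nu\in\Z/N\Z$, a square $i\in\Z/N_0\Z$ and a word $w$. Their relative area is larger than $(1-\eta)^2$. The map $\Phi^b$ permutes them by translations, according to
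$$
(\nu,i,w)\mapsto(\nu+1,i+1,\pi(w)).
$$
This is a single cycle, because $N$, $N_0$ and $5^n$ are pairwise coprime. In particular $(\Phi^b)^Q$ is the identity on each rectangle.

\smallskip
$\bullet$ Set
$$
g=\tfrac1q\,\chi_1(I)\chi_2(J)\big(I+b(\tau,\theta,J)\big).
$$
Here $\chi_i$ is independent of $t$ and has compact support in $]0,c_i[$. We take $\chi_1=1$ on $[\frac\eta2c_1,(1-\frac\eta2)c_1]$, and $\chi_2=1$ on an open interval which contains the $J$--projections of the squares and of the support of $b_0$. A polynomial choice of $q\geq t$ gives $\norm g_{C^\ka}\leq1/t$. Let
$$
Y_0=\big[\tfrac\eta q,\tfrac{1-\eta}q\big]\times[\eta c_1,(1-\eta)c_1]\times R,
$$
where $R$ is one of the rectangles with word $0$.

Where the cutoffs equal $1$, the function $I+b$ is conserved. Since $|b|\leq1/t$, the orbits issued from $Y_0$ never leave this region. Along them $\dot\tau=1/q$, and $(\theta,J)$ follows the Hamiltonian $b$ with $\tau$ as time. As $b$ vanishes for $\tau\in[0,1/q]$, the map $\varphi^q$ is $(\tau,I,\theta,J)\mapsto(\tau,I,\Phi^b(\theta,J))$ on the sets $Y_{qm'}$. This gives the periodicity. It also gives the disjointness, since the value of $\tau$ determines $m$ modulo $q$. The relative volume is larger than $1-8\eta$. On each $Y_m$ the angles $\tau$ and $\theta$ vary by at most $1/q$ and $2/N$, which gives the bound on the diameters.

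\smallskip
$\bullet$ The intervals $I_j$, $j\in\Z_5^r$, are separated by gaps of size at least $10^{-r}\gamma$. So there is a function $\widehat h_j(\theta,J)$ of polynomial norm, supported in the interior of the annulus, which equals $1$ near the rectangles with $\rho(w)=j$ and $0$ near the others. We set $h_j=\chi_0(q\tau)\chi_1(I)\widehat h_j$ for $0\leq\tau<1$, where $\chi_0$ has compact support in $]0,1[$ and equals $1$ near $[\eta,1-\eta]$.
\end{proof}

\subsection{Coupling with an arbitrary map}

Let $Z$ be as in Theorem~\ref{thm:product}, with its volume normalized to $1$. From now on $\norm\cdot$ is the norm of $L^2(Z)$. We need finitely many kicks which act efficiently on all functions, however irregular. They come from the inequality of Margulis \cite{Ma}, in the form of Gabber and Galil \cite{GG}: \emph{there is $C$ such that each $v\in L^2(\T^2)$ with zero mean satisfies}
$$
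\int|v|^2\leq C\int\big(|v(x+x',x')-v(x,x')|^2+|v(x,x+x')-v(x,x')|^2\big)\,dx\,dx'.
$$

\begin{lemma}\label{lem:gap}
Given $\eta\in\,]0,\frac12[$, there are finitely many functions $k_j\in C^\infty_c(Z)$ and $c>0$ such that every measurable $v:Z\to[-1,1]$ with zero mean satisfies
$$
\sum_j\norm{v\circ\Phi^{k_j}-v}^2\geq c\,(\norm v^2-2\eta).
$$
\end{lemma}

\begin{proof}
For $X\subset Z$, set ${\rm Var}_X(v)=\min_{b\in\R}\int_X|v-b|^2$. Each point of $Z$ lies in an open cube $X$ which is contained in a much larger Darboux chart. Identify $X$ with a product of two-dimensional tori. The variance on a product is at most the sum of the averaged partial variances. Hence ${\rm Var}_X(v)\leq C\sum_S\int_X|v\circ S-v|^2$, where $S$ runs over the two shears of each factor. On each of two pieces of $X$, the map $S$ is a linear shear followed by a translation, and both extend as time-one maps of functions with compact support in the chart. By the triangle inequality,
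\begin{equation}\label{eq:poincare}
{\rm Var}_X(v)\leq C\sum_j\norm{v\circ\Phi^{k_j}-v}^2
\end{equation}
for a finite family $(k_j)$. If two open sets $X,X'$ intersect, then ${\rm Var}_{X\cup X'}\leq C({\rm Var}_X+{\rm Var}_{X'})$, as one sees by comparing the two means on $X\cap X'$. So (\ref{eq:poincare}) also holds for a connected finite union $X$ of cubes, which we choose with $|X|>1-\eta$. Finally $|\int_Xv|\leq\eta$, so that $\norm v^2\leq{\rm Var}_X(v)+\eta^2/(1-\eta)+\eta\leq{\rm Var}_X(v)+2\eta$.
\end{proof}

\begin{definition}
A {\em tower} of height $Q$ for a map $F$ of $Y\times Z$ is a family of disjoint compact sets $(Y_m)_{m\in\Z/Q\Z}$ in $Y$, called floors, such that:
\begin{itemize}
\item on $Y_m\times Z$ one has $F=\varphi_m\times f_m$, where $\varphi_m:Y_m\to Y_{m+1}$ is a volume preserving homeomorphism and $f_m$ is a symplectic diffeomorphism of $Z$;
\item $Y_0$ is a cell, on which $\varphi_{Q-1}\circ\cdots\circ\varphi_0=\Id$.
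\end{itemize}
If a function $u$ depends only on $z$ on each $Y_m\times Z$, its {\em period average} is the restriction of $\frac1Q\sum_{m=1}^Qu\circ F^m$ to $Y_0\times Z$. It is a function of $z$ alone.
\end{definition}

The next proposition is the step which will be iterated.

\begin{prop}\label{prop:step}
Let $Y$ be a cell, let $f$ be a symplectic diffeomorphism of $Z$, and let $\mathcal F$ be a finite set of measurable functions $Z\to[-1,1]$ with zero mean. For all $\ka$ and $\delta>0$, there is an admissible Hamiltonian $P$ on ${\rm int}\,Y\times Z$, with $\norm P_{C^\ka}<\delta$, such that $(\Id\times f)\circ\Phi^P$ has a tower with the following properties. The floors have diameter less than $\delta$ and total volume larger than $(1-\delta)|Y|$, and the period average of each $\Psi\in\mathcal F$ has norm less than $\delta$.
\end{prop}

\begin{proof}
Fix $\eta<\min(\delta,\frac12)$ with $(2\eta)^{1/4}<\delta$. We index the functions of Lemma~\ref{lem:gap} by nonzero elements $j\in\Z_5^r$, for a suitable $r$, and set $k_j=0$ for the other indices, in particular for $j=0$. Apply Proposition~\ref{prop:machine} with a large $t$, and set $a=1/\lceil t^{C+1}\rceil$. Let $P$ be the concatenation of the two Hamiltonians
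$$
a\sum_jh_j(y)k_j(z)\qquad\hbox{and then}\qquad g(y),
$$
each multiplied by a fixed bump function of time with integral $1$. Then $\norm P_{C^\ka}=O(1/t)$.

Since the $h_j$ are constant near each $Y_m$, these sets form a tower of height $qQ$. Its fiber maps are $f\circ\Phi_a^{k_{j_m}}$ on the floor $Y_{qm}$, where $j_m=\rho(\pi^m(0))$, and $f$ on the other floors. Introduce the unitary operators and the function
$$
U_jv=v\circ f^q\circ\Phi_a^{k_j},\qquad\overline\Psi=\frac1q\sum_{l=0}^{q-1}\Psi\circ f^{-l}.
$$
Note that $|\overline\Psi|\leq1$ and that $\overline\Psi$ has zero mean. Grouping the terms $q$ at a time, we see that the period average of $\Psi$ is
$$
\Psi^*=\frac1Q\sum_{m=1}^QU_{j_0}\cdots U_{j_{m-1}}\overline\Psi .
$$

\smallskip
$\bullet$ We cut this sum into blocks of length $T=5^t$. By the second item of Proposition~\ref{prop:prg}, the blocks start at the words $(s,0)$, each of which occurs equally often. The operators which precede a block form a unitary factor. By convexity,
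$$
\norm{\Psi^*}^2\leq\E_s\Big\Vert\frac1T\sum_{i=1}^TU_{j(s,0)}\cdots U_{j(s,i-1)}\overline\Psi\Big\Vert^2 .
$$
When the square is expanded, the term with indices $i<i'$ is $\E_s\langle\overline\Psi,U_{j(s,i)}\cdots U_{j(s,i'-1)}\overline\Psi\rangle$. We apply the third item of Proposition~\ref{prop:prg}, with $A_l(j)=U_j$ for $i\leq l<i'$ and $A_l(j)=\Id$ otherwise. Setting $\jP=\E_jU_j$, we obtain
\begin{equation}\label{eq:blocks}
\norm{\Psi^*}^2\leq2^{-t}+\frac1{T^2}\sum_{i,i'=1}^T\norm{\jP^{|i-i'|}\overline\Psi}.
\end{equation}

\smallskip
$\bullet$ Let $v$ have zero mean, with $|v|\leq1$. Set $v'=v\circ f^q$ and $v_j=v'\circ\Phi_a^{k_j}$, so that $v_0=v'$. Since $1/a$ is an integer, $\norm{v_j-v'}\geq a\norm{v'\circ\Phi^{k_j}-v'}$. By Lemma~\ref{lem:gap},
$$
\norm v^2-\norm{\jP v}^2=\tfrac12\,\E_{j,j'}\norm{v_j-v_{j'}}^2\geq5^{-2r}\sum_j\norm{v_j-v'}^2\geq c'a^2(\norm v^2-2\eta),
$$
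where $c'>0$ does not depend on $t$. The function $\jP v$ again has zero mean and is bounded by $1$. Hence $\norm{\jP^m\overline\Psi}^2\leq2\eta+(1-c'a^2)^m$, and (\ref{eq:blocks}) becomes
$$
\norm{\Psi^*}^2\leq2^{-t}+\sqrt{2\eta}+O\Big(\frac1{a^2\,5^t}\Big).
$$
Since $1/a$ is polynomial in $t$, this is less than $\delta^2$ for $t$ large.
\end{proof}

No derivative of $f$ appears in these estimates. This is why no domination is needed, and why the proposition can be applied again to the return map of the tower.

\section{Ergodic components and proof of Theorem~\ref{thm:main}}

\subsection{Nested towers: proof of Theorem~\ref{thm:product}}

We normalize the volume of $Y$ to $1$ and assume $\ka\geq2$. Fix numbers $\delta_\ell>0$ with $\sum_{\ell\geq0}\delta_\ell<\delta/2$. Fix also functions $\psi_i:Z\to[-1,1]$ with zero mean, whose span is dense in the space of $L^2$ functions with zero mean. We construct admissible Hamiltonians $P_\ell$ on $Y\times Z$, and towers $(Y_{\ell,m})$ of height $Q_\ell$ for $F_\ell=(\Id\times f)\circ\Phi^{P_\ell}$. We set $\jC_\ell=\bigcup_mY_{\ell,m}$. We start from $P_0=0$, $Q_0=1$ and a closed box $Y_{0,0}\subset Y$ of volume larger than $1-\delta/2$.

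\medskip\noindent
{\bf 1.} Assume that the step $\ell$ has been performed. On $Y_{\ell,0}\times Z$ one has $F_\ell^{Q_\ell}=\Id\times f^{(\ell)}$ for some symplectic diffeomorphism $f^{(\ell)}$. Consider the finitely many functions
\begin{equation}\label{eq:obs}
u(y,z)={\bf 1}_{Y_{\ell',m}}(y)\,\psi_i(z),\qquad i,\ell'\leq\ell,\quad m\in\Z/Q_{\ell'}\Z .
\end{equation}
Let $u^*$ be the period average of $u$ for the present tower, and set $\Psi_u=u^*\circ(f^{(\ell)})^{-1}$. This function has zero mean and is bounded by $1$. Apply Proposition~\ref{prop:step} to the cell $Y_{\ell,0}$, the map $f^{(\ell)}$ and the functions $\Psi_u$. We get a Hamiltonian $P$ and a tower of some height $Q$. Set
$$
P_{\ell+1}(t,\cdot)=P_\ell(t,\cdot)+P\big(t,(\Phi_t^{P_\ell})^{-1}(\cdot)\big),\qquad\hbox{so that}\qquad F_{\ell+1}=F_\ell\circ\Phi^P .
$$
The map $\Phi^P$ is supported in $Y_{\ell,0}\times Z$, so the return map of $F_{\ell+1}$ to this set is $(\Id\times f^{(\ell)})\circ\Phi^P$. Transporting the new floors along the old tower, we obtain a tower for $F_{\ell+1}$ of height $Q_{\ell+1}=Q_\ell Q$, with $Y_{\ell+1,m}\subset Y_{\ell,m\bmod Q_\ell}$. The average of $u$ over one passage through the old tower is the value of $\Psi_u$ at the end of that passage. So the new period average of $u$ is the period average of $\Psi_u$ estimated in Proposition~\ref{prop:step}.

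We can therefore ensure that the new floors have diameter less than $\delta_\ell$, that $|\jC_{\ell+1}|>|\jC_\ell|-\delta_\ell$, that the period averages of the functions (\ref{eq:obs}) have norm less than $\delta_\ell$, and that $\norm{P_{\ell+1}-P_\ell}_{C^{\ka+\ell}}$ is less than $\delta_\ell$ and as small as we wish.

\medskip\noindent
{\bf 2.} A long orbit segment which starts on any floor consists of full periods, apart from at most $2Q_{\ell+1}$ terms. The fiber maps preserve the volume. Hence there is $N_\ell$ such that, for $F=F_{\ell+1}$ and all $u$ in (\ref{eq:obs}),
\begin{equation}\label{eq:open}
\Big\Vert\frac1{N_\ell}\sum_{m=1}^{N_\ell}u\circ F^m\Big\Vert_{L^2(\jC_{\ell+1}\times Z)}<2\delta_\ell .
\end{equation}
The operator $u\mapsto u\circ\Phi^{P'}$ on $L^2(Y\times Z)$ is unitary, and depends continuously, in the strong topology, on $P'$ in the $C^2$ norm. So (\ref{eq:open}) is an open condition on the Hamiltonian. We choose all later perturbations so small that it holds in the limit.

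\medskip\noindent
{\bf 3.} The sequence $(P_\ell)$, extended by $0$, converges in the $C^\infty$ topology to a function $P_\infty$ with $\norm{P_\infty}_{C^\ka}<\delta$, which vanishes outside $]0,1[\times Y\times Z$. Set $F=(\Id\times f)\circ\Phi^{P_\infty}$ and $\jC=\bigcap_\ell\jC_\ell$. Then $|\jC|>1-\delta$, and $F_\ell\to F$ pointwise. Consequently, on $\jC\times Z$,
$$
F(y,z)=(\varphi(y),f_y(z)),\qquad\varphi(\jC\cap Y_{\ell,m})\subset\jC\cap Y_{\ell,m+1}.
$$
Since the diameters of the floors tend to $0$, $\jC$ is a Cantor set and $\varphi$ is conjugate to the odometer $x\mapsto x+1$ on $\varprojlim\Z/Q_\ell\Z$. So $\varphi$ is uniquely ergodic. It preserves the Lebesgue measure of $\jC$, because $F$ preserves the volume, and it is therefore ergodic for this measure.

Let $v\in L^2(\jC\times Z)$ be $F$--invariant. Its scalar product with a function $u$ of the form (\ref{eq:obs}) equals its scalar product with any time average of $u$. By (\ref{eq:open}), with $\ell\to\infty$, this product is $0$. The functions (\ref{eq:obs}) span a dense subspace of the orthogonal complement of the functions of $y$. Hence $v$ depends only on $y$, and so it is constant. \qed

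\subsection{Suspension: proof of Theorem~\ref{thm:main}}

We may assume $\ka\geq2$. Apply Proposition~\ref{prop:split} with $\eta=\delta/2$. Choose a box $Y'$ with closure in $Y$, such that $Y'\times\T\times K$ still has relative measure larger than $1-\delta/2$. Its Liouville measure is $|Y'|\,|K|$, where $K$ is measured by the product of $dI$ and the Liouville measure of $G^{-1}(E)$.

\smallskip
$\bullet$ Choose an open set $\jD$, with compact closure in $\{(I,x)\in\R\times\jN\mid0<I<A(x)\}$, which contains $(I,\varpi(w))$ for all $(I,w)\in K$. Let $\chi\in C_c^\infty(V)$ be equal to $1$ near the compact set
$$
\{y\in\overline{Y'},\ (I,\varpi(w))\in\overline\jD,\ |G(w)-E|\leq e/2\}.
$$
For small $\eps>0$, the set
$$
\big\{w\in W\mid\big((E-G(w))/\eps,\ \varpi(w)\big)\in\jD\big\}
$$
is open, relatively compact and invariant under the flow of $G$. Take a vector field on $W$ along which $G$ has derivative $1$, and send $(I,w)\in K$ to the image of $w$ by its flow at time $-\eps I$. For small $\eps$, this embeds $K$ into the previous set. Let $Z$ be the connected component which contains the image. Then $Z$ is invariant under the flow of $G$, and its symplectic volume is at least $(1-o(1))\,\eps\,|K|$ as $\eps\to0$.

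\smallskip
$\bullet$ Fix a small $\eps$. Apply Theorem~\ref{thm:product} to $Y'$, $Z$ and $f=\Phi^G_{1/\eps}$, with $\norm P_{C^\ka}$ and $|Y'\setminus\jC|$ very small with respect to $\eps$. Define a smooth function on $\T\times Y\times W$ by
$$
\widehat P(\tau,y,w)=P\big(\tau/\eps,\,y,\,\Phi^G_{-\tau/\eps}(w)\big),\qquad0\leq\tau<1,
$$
and set
$$
H'=H+\chi\cdot(\eps I+\widehat P).
$$
Then $\norm{H'-H}_{C^\ka}=O(\eps)$. In particular the total Liouville measure of $H'^{-1}(E)$ tends to that of $\Sigma$.

\smallskip
$\bullet$ The level $H'^{-1}(E)$ contains the graph
$$
\big\{I=(E-G(w)-\widehat P(\tau,y,w))/\eps,\quad(y,\tau,w)\in Y'\times\T\times Z\big\},
$$
near which $\chi=1$. On this graph the Liouville measure is $\eps^{-1}dy\,d\tau\,dw$. Moreover $\dot\tau=\eps$, and the variables $(y,w)$ starting at $\tau=0$ evolve by $(\Id\times\Phi_t^G)\circ\Phi_t^P$ until the next return. So the graph is invariant, and the return map to $\{\tau=0\}$ is $(\Id\times f)\circ\Phi^P$, with constant return time. The union of the orbits through $\jC\times Z$ is thus an ergodic component. Its measure is
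$$
\eps^{-1}|\jC|\,|Z|\geq(1-o(1))\,|Y'|\,|K|,
$$
and for small $\eps$ this is more than $1-\delta$ times the total measure. \qed

\subsection{The examples: proof of Corollary~\ref{cor:examples}}

In each case we compute the symmetry rank.

\smallskip
$\bullet$ In the first case, take $\Gamma=SU(4)$ acting on $z$. The face $\sigma$ is a ray, $O=\C P^3$ and $M_\sigma=\{z\neq0\}$. As $E$ is a regular value, $\Sigma\cap\{z=0\}$ is empty or is a submanifold of codimension $8$ in $\Sigma$. Its complement is connected and has full measure.

\smallskip
$\bullet$ In the second case, Jacobi coordinates give $H=\frac12|z|^2+K(x)$, where $z\in\C^3$ describes the center of mass and $K$ is a rotation invariant function of $x\in T^*\R^{3N-3}$. Take $\Gamma=SU(3)\times SO(3)$, acting on $z$ and on $x$. Then $O=\C P^2\times S^2$ and $M_\sigma=\{z\neq0,\ L(x)\neq0\}$, where $L$ is the internal angular momentum. As above, $\Sigma\cap\{z\neq0\}$ is connected and has full measure. It is an $S^5$--bundle over the open set $\{K<E\}$, which is therefore connected. The algebraic set $\{L=0\}$ has codimension at least $2$, so its removal affects neither the connectedness nor the measure.

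\smallskip
$\bullet$ In the third case, $\Gamma$ acts on $T^*\Gamma\simeq\Gamma\times\mathfrak g^*$ by left translations, and $\Sigma$ is the product of $\Gamma$ with an ellipsoid. Take for $\sigma$ the open chamber, so that $\dim O=\dim\Gamma-{\rm rank}\,\Gamma$. The singular elements of $\mathfrak g^*$ form a cone of codimension $3$, hence $M_\sigma\cap\Sigma$ is connected and has full measure. \qed

\end{document}
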